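\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{From Sobolev to Poincar\'e: isoperimetric inequalities, separating sets, and connectivity in metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,d,\mu)$ be a complete, doubling metric measure space and let $1<p<\infty$. We prove that $X$ supports a $(1,p)$-Poincar\'e inequality if and only if it supports a $p$-Sobolev inequality for compactly supported functions and, for some $t<p$, all balls $B=B(x,r)$ and Borel sets $E$ satisfy
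\[
\min\{\mu(B\cap E),\,\mu(B\setminus E)\}\le Cr^t\,\HH^{-t}_r(\partial E\cap\lambda B).
\]
Here $\partial E$ is the topological boundary and $\HH^{-t}_r$ is the Hausdorff content of codimension $t$.

It follows that $X$ supports some Poincar\'e inequality if and only if it is linearly connected and supports some Sobolev inequality. We also characterize Ahlfors regular Loewner spaces by a Sobolev inequality and annular connectivity, and we find the geometric condition under which Gaussian upper bounds for the heat kernel of a manifold imply the matching lower bounds.

With no connectivity assumption, we show that a space with a Sobolev inequality is a regular image of finitely many geodesic spaces with Poincar\'e inequalities, under a map which preserves Sobolev functions and their gradients. Finally, the global isoperimetric inequality implies the $(1,1)$-Poincar\'e inequality when the measures of balls exceed their least possible value by a factor of at most $A<2$. The threshold $2$ is sharp.
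\end{abstract}

\tableofcontents

\section{Introduction}

In $\R^n$, $n\ge2$, the isoperimetric inequality $|E|^{(n-1)/n}\le CP(E)$ is the geometric form of the Sobolev inequality for compactly supported functions, and the relative isoperimetric inequality
\[
\min\{|B_r\cap E|,\,|B_r\setminus E|\}\le CrP(E,B_r)
\]
is the geometric form of the Poincar\'e inequality. In a metric measure space the two kinds of inequalities have different standing. The Poincar\'e inequality, together with a doubling measure, is the basic hypothesis of first-order analysis \cite{HK98,Ch99,BB11,HKST}. The Sobolev inequality is one of its consequences, by the theorems of Saloff-Coste \cite{SC92} and of Haj\l asz and Koskela \cite{HaKo00}. It is strictly weaker: two copies of $\R^n$ joined at a point satisfy the Euclidean isoperimetric inequality, but no $(1,p)$-Poincar\'e inequality with $p\le n$.

The same asymmetry appears in the recent work of Kline, Lahti, Li, and Zhou \cite{KLLZ} on the fractional perimeter $P_\theta$. They show that the relative fractional isoperimetric inequalities with the Bourgain--Brezis--Mironescu factor $(1-\theta)$ are equivalent to the $(1,1)$-Poincar\'e inequality. The global inequalities are then derived from the relative ones, and what they recover from the global inequalities is a lower bound on the measure of balls. Other converse results, such as \cite{KMR15,AGH20}, also concern the measure.

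In this paper we determine exactly what must be added to the Sobolev inequality in order to recover the Poincar\'e inequality. Throughout, $(X,d,\mu)$ is complete and doubling. We say that $X$ supports a \emph{$p$-Sobolev inequality} if there are $\kappa>1$ and $C_S\ge1$ such that
\begin{equation}\label{eq:Sob}
\left(\fint_B|u|^{\kappa p}\,d\mu\right)^{1/\kappa}\le C_S\fint_B\big(r^pg_u^p+|u|^p\big)\,d\mu
\end{equation}
whenever $B=B(x,r)$ and $u\in N^{1,p}(X)$ vanishes outside $B$. Here $g_u$ is the minimal $p$-weak upper gradient of $u$. For $t>0$, we say that $X$ supports a \emph{relative isoperimetric inequality of codimension $t$} if there are $C_R,\lambda\ge1$ such that
\begin{equation}\label{eq:RI}
\min\{\mu(B\cap E),\,\mu(B\setminus E)\}\le C_R\,r^t\,\HH^{-t}_r(\partial E\cap\lambda B)
\end{equation}
for all balls $B=B(x,r)$ and all Borel sets $E$, where $\partial E$ is the topological boundary and
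\[
\HH^{-t}_r(F):=\inf\Big\{\sum_i\frac{\mu(B(x_i,r_i))}{r_i^t}:\ F\subset\bigcup_iB(x_i,r_i),\ r_i\le r\Big\}.
\]
Condition \eqref{eq:RI} involves neither gradients nor rectifiable curves. It says that a ball cannot be cut in two by a thin set. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(X,d,\mu)$ be a complete, doubling metric measure space and let $1<p<\infty$. The following are quantitatively equivalent.
\begin{enumerate}
\item[(i)] $X$ supports a $(1,p)$-Poincar\'e inequality.
\item[(ii)] $X$ supports a $p$-Sobolev inequality and a relative isoperimetric inequality of codimension $t$ for some $0<t<p$.
\end{enumerate}
\end{theorem}

The implication $(i)\Rightarrow(ii)$ follows in a standard way from \cite{HaKo00} and the theorem of Keith and Zhong \cite{KZ08}. The new part is the converse. Neither condition in $(ii)$ can be omitted, and $t=p$ is not enough, see Remark~\ref{rem:sharp}.

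For $p=1$, the Poincar\'e inequality is characterized by the size of separating sets alone, see Korte and Lahti \cite{KoLa14} and Caputo and Cavallucci \cite{CC}. The latter authors show that for $p>1$ their condition is necessary but not sufficient, and they ask for additional assumptions under which it becomes a characterization. Theorem~\ref{thm:main} is a characterization of this kind, with Hausdorff content of codimension $t<p$ in place of their weighted Hausdorff measure of codimension $p$, and its additional assumption is itself necessary. The characterizations for $p>1$ in \cite{Ke03,EB19} are of a different nature, as they require good curves between any two prescribed points.

For large $t$, condition \eqref{eq:RI} reduces to connectivity. We call $X$ \emph{linearly connected} if there is $L\ge2$ such that any two points $y,z$ can be joined by a curve of diameter at most $Ld(y,z)$. We call $X$ \emph{annularly connected} if, in addition, any two points of an annulus $B(x,2r)\setminus B(x,r)$ can be joined by a curve in $B(x,Lr)\setminus B(x,r/L)$. The curves need not be rectifiable. Below, $Q>1$ is any relative lower mass bound exponent of $\mu$, see \eqref{eq:Q}.

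\begin{theorem}\label{thm:conn}
Let $(X,d,\mu)$ be a complete, doubling metric measure space supporting a $p$-Sobolev inequality, $1\le p<\infty$.
\begin{enumerate}
\item[(i)] If $X$ is linearly connected, then it supports a $(1,q)$-Poincar\'e inequality whenever $q\ge p$ and $q>Q$.
\item[(ii)] If $X$ is annularly connected, then the same holds whenever $q\ge p$ and $q>Q-\sigma$, where $0<\sigma<Q-1$ depends only on $Q$, $L$, and the doubling constant.
\end{enumerate}
Consequently, a complete, doubling metric measure space supports a Poincar\'e inequality for some exponent if and only if it is linearly connected and supports a Sobolev inequality for some exponent.
\end{theorem}

In particular, for geodesic doubling spaces the two inequalities define the same class of spaces, and they differ only in the range of exponents. The range in $(i)$ is sharp. The small gain in $(ii)$ is what is needed to reach the Loewner spaces of Heinonen and Koskela \cite{HK98}, on which the metric theory of quasiconformal maps is built.

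\begin{corollary}\label{cor:Loewner}
A complete Ahlfors $Q$-regular space, $Q>1$, is $Q$-Loewner if and only if it is annularly connected and supports a $Q$-Sobolev inequality.
\end{corollary}

On a doubling Riemannian manifold, the $2$-Sobolev inequality corresponds to the Gaussian upper bound for the heat kernel $h_s(x,y)$, and the $(1,2)$-Poincar\'e inequality to the two-sided bound \cite{Gr91,SC92}. The passage from the first to the second has been characterized by regularity properties of harmonic functions or of the heat semigroup \cite{HS01,Co03,BCF16}. Theorem~\ref{thm:main} gives a criterion which refers only to the distance and the measure.

\begin{corollary}\label{cor:heat}
Let $M$ be a complete, connected Riemannian manifold whose volume $\mu$ is doubling, and suppose that $h_s(x,x)\le C/\mu(B(x,\sqrt s))$ for all $x\in M$ and $s>0$. Then $M$ supports a $(1,q)$-Poincar\'e inequality whenever $q\ge2$ and $q>Q$. Moreover, the two-sided Gaussian bound, or equivalently the parabolic Harnack inequality, holds if and only if \eqref{eq:RI} holds for some $0<t<2$.
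\end{corollary}

Next we drop all connectivity assumptions. Let $(Y,\rho,\nu)$ be a disjoint union of finitely many metric measure spaces $Y_i$, where $\rho=\infty$ between different pieces. In analogy with David and Semmes \cite{DS97}, we call a map $\pi:Y\to X$ \emph{regular} if it is $1$-Lipschitz, $\pi_\#\nu=\mu$, and for some $c>0$,
\begin{equation}\label{eq:regular}
\nu(B_Y(z,r))\ge c\,\mu(B(\pi(z),r))\qquad\text{for all }z\in Y,\ r>0.
\end{equation}
Such a map has bounded multiplicity. The following theorem says that every space with a Sobolev inequality is obtained from spaces with Poincar\'e inequalities by identifying points, as in the example of two copies of $\R^n$.

\begin{theorem}\label{thm:structure}
Let $(X,d,\mu)$ be a complete, doubling metric measure space supporting a $p$-Sobolev inequality, $1\le p<\infty$. Then there is a regular map $\pi:Y=Y_1\sqcup\dots\sqcup Y_N\to X$ such that
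\begin{enumerate}
\item[(i)] each $Y_i$ is complete, geodesic, and doubling, and supports a $(1,q)$-Poincar\'e inequality whenever $q\ge p$ and $q>Q$;
\item[(ii)] $\pi$ is injective outside a null set, and $u\mapsto u\circ\pi$ maps $N^{1,p}(X)$ isometrically onto $N^{1,p}(Y)$, with $g_{u\circ\pi}=g_u\circ\pi$ almost everywhere.
\end{enumerate}
Conversely, if finitely many complete, doubling spaces supporting a $(1,p)$-Poincar\'e inequality admit a regular map to $X$, then $X$ supports a $p$-Sobolev inequality.
\end{theorem}

Finally, we return to the global isoperimetric inequalities of \cite[Corollary~1.6 and Remark~1.7]{KLLZ}. These were deduced there from the $(1,1)$-Poincar\'e inequality, and we obtain implications in the opposite direction.

\begin{theorem}\label{thm:iso}
Let $(X,d,\mu)$ be complete, unbounded, and Ahlfors $Q$-regular, $Q>1$. Consider, for all bounded measurable sets $E$, the inequalities
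\begin{align}
\mu(E)^{(Q-1)/Q}&\le C_I\,P(E,X),\label{eq:iso}\\
\mu(E)^{(Q-\theta)/Q}&\le C_I(1-\theta)P_\theta(E,X).\label{eq:fraciso}
\end{align}
\begin{enumerate}
\item[(i)] If \eqref{eq:iso} holds, or if \eqref{eq:fraciso} holds along a sequence $\theta\to1^-$, then $X$ supports a $1$-Sobolev inequality. Hence $X$ supports a $(1,q)$-Poincar\'e inequality for all $q>Q$ if it is linearly connected, and is $Q$-Loewner if it is annularly connected.
\item[(ii)] If \eqref{eq:iso} holds, then $\mu(B(x,r))\ge(r/(QC_I))^Q$ for all balls. If also
\begin{equation}\label{eq:A}
\mu(B(x,r))\le A\Big(\frac r{QC_I}\Big)^Q
\end{equation}
for all balls and some $A<2$, then $X$ supports a $(1,1)$-Poincar\'e inequality. This fails for $A=2$.
\end{enumerate}
\end{theorem}

No connectivity is assumed in $(ii)$. Under \eqref{eq:iso} and \eqref{eq:A} with $A<2$, the fractional Poincar\'e, isoperimetric, and boxing inequalities of \cite{KLLZ} therefore all hold.

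The idea behind Theorem~\ref{thm:main} is as follows. A Poincar\'e inequality says that $u(x)$ is close to the values of $u$ on \emph{most} of a ball around $x$. We show that a Sobolev inequality makes $u(x)$ close to the values of $u$ on a \emph{fixed small fraction} of the ball, for all $x$ outside a set of small Hausdorff content. By \eqref{eq:RI}, every intermediate level set of $u$ contains such a point. Thus each intermediate value is almost attained on a fixed fraction of the ball, and this is possible only if these values are close together. The pointwise estimate uses De Giorgi's iteration, in a form similar to the potential estimates of Kilpel\"ainen and Mal\'y \cite{KM94}. The closest precedent we know for the argument as a whole is in the theory of varifolds, where Menne \cite{Me16} derived Poincar\'e inequalities with several medians from the isoperimetric inequality, and Menne and Scharrer \cite{MS} obtained oscillation bounds from indecomposability.

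Section~\ref{sec:prelim} collects definitions and the known results that we use. The pointwise estimate is proved in Section~\ref{sec:pointwise}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:conn} contains Theorem~\ref{thm:conn} and the two corollaries. Theorems~\ref{thm:structure} and~\ref{thm:iso} are proved in Sections~\ref{sec:structure} and~\ref{sec:iso}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Doubling measures}

Our standing assumptions are that $(X,d)$ is complete and that $\mu$ is a Borel regular measure with
\[
0<\mu(B(x,2r))\le C_\mu\,\mu(B(x,r))<\infty
\]
for all open balls. Then closed bounded sets are compact, the Lebesgue differentiation theorem holds, and the Hardy--Littlewood maximal operator $\mathcal M$ is of weak type $(1,1)$. We write $\lambda B=B(x,\lambda r)$ if $B=B(x,r)$. The symbols $C$, $c$, and $\lesssim$ refer to positive constants that depend only on the exponents and constants in the hypotheses.

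We fix $Q>1$ and $C_Q\ge1$ such that
\begin{equation}\label{eq:Q}
\frac{\mu(B(y,r))}{\mu(B(x,R))}\ge C_Q^{-1}\Big(\frac rR\Big)^Q,\qquad 0<r\le R,\quad y\in B(x,R).
\end{equation}
Such numbers exist by doubling. If $X$ is \emph{Ahlfors $Q$-regular}, that is, $\mu(B(x,r))$ is comparable to $r^Q$ for $0<r<2\diam X$, then \eqref{eq:Q} holds with that $Q$. If $X$ is connected, then by \cite[Corollary~3.8]{BB11} there is also $s_0>0$, depending only on $C_\mu$, such that
\begin{equation}\label{eq:reverse}
\frac{\mu(B(y,r))}{\mu(B(x,R))}\lesssim\Big(\frac rR\Big)^{s_0},\qquad 0<r\le R<2\diam X,\quad y\in B(x,R).
\end{equation}

\subsection{Upper gradients and Poincar\'e inequalities}

A Borel function $g\ge0$ is an \emph{upper gradient} of $u$ if $|u(x)-u(y)|\le\int_\gamma g\,ds$ for every rectifiable curve $\gamma$ with endpoints $x,y$. The space $N^{1,p}(X)$ consists of the functions in $L^p(X)$ having a representative with an upper gradient in $L^p(X)$. Each $u\in N^{1,p}_\loc(X)$ has a minimal $p$-weak upper gradient $g_u$. For Lipschitz $u$ we set
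\[
\Lip_ru(x):=\sup_{0<d(x,y)<r}\frac{|u(x)-u(y)|}{d(x,y)},\qquad \Lip u(x):=\lim_{r\to0}\Lip_ru(x),
\]
with $\sup\varnothing=0$, and we let $\Lip^au(x)$ be the limit as $r\to0$ of the Lipschitz constant of $u|_{B(x,r)}$. Then $g_u\le\Lip u\le\Lip^au$ almost everywhere. Besides the chain and Leibniz rules, we use the following facts, valid for $1\le p<\infty$. The first two are in \cite[Chapter~2]{BB11}. The third is \cite[Theorem~1.1]{EB23}, and is due to \cite{AGS13} for $p>1$.

\begin{enumerate}
\item[(N1)] $N^{1,p}_\loc(X)$ is a lattice, and $g_u=g_v$ almost everywhere on $\{u=v\}$.
\item[(N2)] If $u_k\to u$ and $g_k\to g$ in $L^p_\loc(X)$, where $u_k\in N^{1,p}_\loc(X)$ and $g_{u_k}\le g_k$, then $u\in N^{1,p}_\loc(X)$ and $g_u\le g$.
\item[(N3)] For each $u\in N^{1,p}(X)$ there are Lipschitz functions $u_k$ with bounded support such that $u_k\to u$ and $\Lip^au_k\to g_u$ in $L^p(X)$.
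\end{enumerate}

The space $X$ supports a \emph{$(q,p)$-Poincar\'e inequality} if there are $C,\tau\ge1$ such that
\begin{equation}\label{eq:PI}
\left(\fint_B|u-u_B|^q\,d\mu\right)^{1/q}\le Cr\left(\fint_{\tau B}g^p\,d\mu\right)^{1/p}
\end{equation}
for all balls $B=B(x,r)$, all $u\in L^1_\loc(X)$, and all upper gradients $g$ of $u$. Under our standing assumptions, the following hold quantitatively.

\begin{enumerate}
\item[(P1)] If \eqref{eq:PI} holds with $q=1$ for all Lipschitz $u$ and $g=\Lip u$, then $X$ supports a $(1,p)$-Poincar\'e inequality \cite[Theorem~2]{Ke03}.
\item[(P2)] A $(1,p)$-Poincar\'e inequality implies a $(\kappa p,p)$-Poincar\'e inequality for some $\kappa>1$ \cite[Theorem~5.1]{HaKo00}.
\item[(P3)] A $(1,p)$-Poincar\'e inequality with $p>1$ implies a $(1,t)$-Poincar\'e inequality for some $1<t<p$ \cite{KZ08}.
\item[(P4)] A space supporting a Poincar\'e inequality is quasiconvex, and hence linearly connected \cite[Theorem~8.3.2]{HKST}.
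\end{enumerate}

\subsection{Sobolev inequalities}

We record three routine properties of \eqref{eq:Sob}.

\begin{lemma}\label{lem:Sob}
Let $1\le p<\infty$.
\begin{enumerate}
\item[(i)] $X$ supports a $p$-Sobolev inequality if, for some $\kappa>1$,
\begin{equation}\label{eq:SobLip}
\left(\fint_B|u|^{\kappa p}\,d\mu\right)^{1/\kappa}\lesssim\frac1{\mu(B)}\int_X\big(r^p(\Lip^au)^p+|u|^p\big)\,d\mu
\end{equation}
for all balls $B=B(x,r)$ and all Lipschitz $u$ vanishing outside $B$.
\item[(ii)] A $p$-Sobolev inequality implies a $q$-Sobolev inequality for every $q>p$.
\item[(iii)] A $(1,p)$-Poincar\'e inequality implies a $p$-Sobolev inequality.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(i)$, let $u\in N^{1,p}(X)$ vanish outside $B$, take $u_k$ from (N3), and let $\varphi=\min\{1,(2-d(x,\cdot)/r)_+\}$. Then $\Lip^a(\varphi u_k)\le\Lip^au_k+|u_k|/r$. Apply \eqref{eq:SobLip} to $\varphi u_k$ on $2B$ and use Fatou's lemma. Since $g_u=0$ almost everywhere outside $B$, this gives \eqref{eq:Sob}.

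For $(ii)$, let $u$ be Lipschitz and vanish outside $B$, and apply \eqref{eq:Sob} to $v=|u|^{q/p}$. By Young's inequality,
\[
r^pg_v^p\lesssim|u|^{q-p}(r\Lip^au)^p\le|u|^q+r^q(\Lip^au)^q,
\]
so \eqref{eq:SobLip} holds with $q$ in place of $p$. For $(iii)$, \eqref{eq:SobLip} follows from (P2) and $|u|\le|u-u_B|+|u_B|$.
\end{proof}

\subsection{Perimeter and fractional perimeter}

The following notions are needed only in Section~\ref{sec:iso}. For an open set $\Omega$, the total variation $\|Du\|(\Omega)$ is the infimum of $\liminf_k\int_\Omega g_k\,d\mu$ over all locally Lipschitz $u_k\to u$ in $L^1_\loc(\Omega)$ and their upper gradients $g_k$. It is lower semicontinuous under $L^1_\loc$ convergence. The \emph{perimeter} is $P(E,\Omega):=\|D\chi_E\|(\Omega)$, and the coarea formula $\|Du\|(X)=\int_\R P(\{u>s\},X)\,ds$ holds, see \cite{Mi03,AD14}. By \cite[Theorem~1.1]{KoLa14}, $X$ supports a $(1,1)$-Poincar\'e inequality if and only if there are $C,\tau\ge1$ with
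\begin{equation}\label{eq:reliso}
\min\{\mu(B\cap E),\,\mu(B\setminus E)\}\le CrP(E,\tau B)
\end{equation}
for all balls $B=B(x,r)$ and measurable sets $E$. For $0<\theta<1$, the \emph{fractional perimeter} of \cite{KLLZ} is
\[
P_\theta(E,X):=\int_E\int_{X\setminus E}\frac{2\,d\mu(y)\,d\mu(x)}{d(x,y)^\theta\,[\mu(B(x,d(x,y)))+\mu(B(y,d(x,y)))]}.
\]

\section{A pointwise form of the Sobolev inequality}\label{sec:pointwise}

For $u\in N^{1,p}_\loc(X)$, $x\in X$, and $r>0$, define the potential
\[
W_u(x,r):=\sum_{j=0}^\infty2^{-j}r\left(\fint_{B(x,2^{-j}r)}g_u^p\,d\mu\right)^{1/p}.
\]
Under a Poincar\'e inequality, a telescoping argument bounds $|u(x)-u_{B(x,r)}|$ by such a potential. The next lemma is what remains of this estimate under a Sobolev inequality. We call $x$ a Lebesgue point of $u$ if $\fint_{B(x,r)}|u-u(x)|\,d\mu\to0$ as $r\to0$.

\begin{lemma}\label{lem:thick}
Suppose that $X$ supports a $p$-Sobolev inequality, $1\le p<\infty$. Then there are $0<a<1$ and $C_0\ge1$, depending only on $p$, $\kappa$, $C_S$, and $C_\mu$, such that for every $u\in N^{1,p}_\loc(X)$, every Lebesgue point $x$ of $u$, and every $r>0$,
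\begin{equation}\label{eq:thick}
\mu\big(\{y\in B(x,r):|u(y)-u(x)|\le C_0W_u(x,r)\}\big)\ge a\,\mu(B(x,r)).
\end{equation}
\end{lemma}

\begin{proof}
Since $\kappa>1$, we can choose $0<a<1$ with $C_\mu(4^pC_Sa)^\kappa\le a$. Let $C_0:=a^{-1/p}$. We may assume that $W_u(x,r)<\infty$. Fix $\eps>0$, write $v:=|u-u(x)|$, $r_j:=2^{-j}r$, $B_j:=B(x,r_j)$, and set
\[
h_j:=C_0r_j\left(\fint_{B_j}g_u^p\,d\mu\right)^{1/p}+2^{-j}\eps,\qquad k_j:=\eps+\sum_{i\ge j}h_i,\qquad a_j:=\frac{\mu(B_j\cap\{v<k_j\})}{\mu(B_j)}.
\]
As $k_j>\eps$ and $x$ is a Lebesgue point, we have $a_j\to1$.

\medskip
\noindent{\it Claim:} If $a_j\le a$, then $a_{j+1}\le a$.

\medskip
\noindent{\it Proof of claim:} Consider
\[
w:=\min\Big\{1,\Big(2-\frac{2d(x,\cdot)}{r_j}\Big)_+\Big\}\cdot\min\Big\{1,\frac{(k_j-v)_+}{h_j}\Big\}.
\]
Then $0\le w\le1$, $w=0$ outside $B_j\cap\{v<k_j\}$, and $w=1$ on $B_{j+1}\cap\{v<k_{j+1}\}$. Moreover,
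\[
g_w\le\frac{g_u}{h_j}+\frac2{r_j}\chi_{\{v<k_j\}},\qquad\text{and}\qquad\frac{r_j^p}{h_j^p}\fint_{B_j}g_u^p\,d\mu\le a
\]
by the choice of $h_j$. Applying \eqref{eq:Sob} to $w$ on $B_j$, we get
\[
\Big(\frac{a_{j+1}}{C_\mu}\Big)^{1/\kappa}\le C_S\big(2^{p-1}(a+2^pa_j)+a_j\big)\le4^pC_Sa.
\]
The claim follows from the choice of $a$.

\medskip
Since $a_j\to1>a$, the claim shows that $a_0>a$. As $k_0=C_0W_u(x,r)+3\eps$, letting $\eps\to0$ gives \eqref{eq:thick}.
\end{proof}

The potential is large only on a set of small content. This is a standard covering estimate, and it is the only place where $t<p$ is used.

\begin{lemma}\label{lem:content}
Let $0<t<p$, $\lambda\ge1$, $B=B(x_0,r)$, and $u\in N^{1,p}_\loc(X)$. Then for every $M>0$,
\[
r^t\,\HH^{-t}_r\big(\{x\in\lambda B:W_u(x,r/5)>M\}\big)\lesssim\frac{r^p}{M^p}\int_{2\lambda B}g_u^p\,d\mu.
\]
\end{lemma}

\begin{proof}
Let $b:=(p-t)/p$ and $c:=1-2^{-b}$, so that $\sum_{j\ge0}c(2^{-j}/5)^b\le1$. If $x\in\lambda B$ and $W_u(x,r/5)>M$, then for one of the radii $r_x=2^{-j}r/5$ we have
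\[
r_x\left(\fint_{B(x,r_x)}g_u^p\,d\mu\right)^{1/p}>cM\Big(\frac{r_x}r\Big)^b,
\]
that is,
\[
\frac{\mu(B(x,r_x))}{r_x^t}<\frac{r^{p-t}}{(cM)^p}\int_{B(x,r_x)}g_u^p\,d\mu.
\]
The balls $B(x,r_x)$ lie in $2\lambda B$. By the $5$-covering lemma, there is a countable disjoint subfamily whose $5$-fold dilates, of radii at most $r$, cover the set in question. Summing over this subfamily and using doubling completes the proof.
\end{proof}

\section{Characterization of the Poincar\'e inequality}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. The key step is the following lemma, in which the two hypotheses are combined.

\begin{lemma}\label{lem:interval}
Assume condition $(ii)$ of Theorem~\ref{thm:main}, and let $0<\eta<1/2$. For every Lipschitz function $u$ and every ball $B=B(x_0,r)$, there is a closed interval $I(B)\subset[\inf_Bu,\sup_Bu]$ such that
\begin{equation}\label{eq:interval}
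\mu(\{y\in B:u(y)\notin I(B)\})\le2\eta\,\mu(B),\qquad|I(B)|\le C_\eta\,r\left(\fint_{2\lambda B}g_u^p\,d\mu\right)^{1/p}.
\end{equation}
Here $C_\eta$ depends only on $\eta$ and the constants in the hypotheses.
\end{lemma}

\begin{proof}
Define
\begin{align*}
\alpha&:=\sup\{s:\mu(B\cap\{u<s\})\le\eta\mu(B)\},\\
\beta&:=\inf\{s:\mu(B\cap\{u>s\})\le\eta\mu(B)\}.
\end{align*}
The sets $B\cap\{u<\alpha\}$ and $B\cap\{u>\beta\}$ each have measure at most $\eta\mu(B)$. In particular they do not cover $B$, so $\inf_Bu\le\alpha\le\beta\le\sup_Bu$. We let $I(B):=[\alpha,\beta]$, and it remains to estimate $\beta-\alpha$.

Let $\alpha<s<\beta$ and $E:=\{u>s\}$. Both $B\cap E$ and $B\setminus E$ have measure greater than $\eta\mu(B)$, and $\partial E\subset\{u=s\}$ by continuity. Thus \eqref{eq:RI} gives
\begin{equation}\label{eq:level}
r^t\,\HH^{-t}_r(\{u=s\}\cap\lambda B)\ge\eta\,\mu(B)/C_R.
\end{equation}
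Write $G:=r(\fint_{2\lambda B}g_u^p\,d\mu)^{1/p}$. By Lemma~\ref{lem:content} and doubling, there is a constant $C_1$, depending also on $\eta$, such that for every $M>C_1G$,
\[
r^t\,\HH^{-t}_r\big(\{x\in\lambda B:W_u(x,r/5)>M\}\big)<\eta\,\mu(B)/C_R.
\]
Fix such an $M$. Comparing with \eqref{eq:level}, we find $x_s\in\lambda B$ with
\[
u(x_s)=s\qquad\text{and}\qquad W_u(x_s,r/5)\le M.
\]
Every point is a Lebesgue point of $u$, so Lemma~\ref{lem:thick} and doubling yield
\[
\mu\big(\{y\in2\lambda B:|u(y)-s|\le C_0M\}\big)\ge a\,\mu(B(x_s,r/5))\ge c\,\mu(2\lambda B).
\]
This holds for every $s\in(\alpha,\beta)$. Integrating in $s$ and using Fubini's theorem, we obtain
\[
(\beta-\alpha)\,c\,\mu(2\lambda B)\le2C_0M\,\mu(2\lambda B).
\]
Letting $M$ decrease to $C_1G$ proves \eqref{eq:interval}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
$(ii)\Rightarrow(i)$. We chain the intervals of Lemma~\ref{lem:interval}, as is commonly done with medians. Let $u$ be Lipschitz and take $\eta:=1/(8C_\mu^2)$. If $D'\subset D$ are balls with $\mu(D)\le C_\mu^2\mu(D')$, then the two exceptional sets in \eqref{eq:interval} have total measure at most $4\eta\mu(D)<\mu(D')$. Hence $I(D)\cap I(D')\ne\varnothing$.

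Fix $B=B(x_0,r)$ and $m\in I(2B)$. For $x\in B$, the observation above applies to consecutive balls in the chain
\[
2B\supset B(x,r)\supset B(x,r/2)\supset\cdots,
\]
and the corresponding intervals shrink to $u(x)$ by continuity. Therefore
\[
|u(x)-m|\le|I(2B)|+\sum_{j=0}^\infty|I(B(x,2^{-j}r))|\lesssim r\,\big(\mathcal M(g_u^p\chi_{4\lambda B})(x)\big)^{1/p}.
\]
Since $p>1$, the weak type estimate for $\mathcal M$ implies that for $0\le f\in L^1(X)$,
\[
\fint_B(\mathcal Mf)^{1/p}\,d\mu\le\int_0^\infty\min\Big\{1,\frac{C\|f\|_{L^1}}{s^p\mu(B)}\Big\}\,ds\lesssim\left(\frac{\|f\|_{L^1}}{\mu(B)}\right)^{1/p}.
\]
It follows that
\[
\fint_B|u-u_B|\,d\mu\le2\fint_B|u-m|\,d\mu\lesssim r\left(\fint_{4\lambda B}(\Lip u)^p\,d\mu\right)^{1/p},
\]
and (P1) gives $(i)$.

$(i)\Rightarrow(ii)$. The Sobolev inequality is Lemma~\ref{lem:Sob}$(iii)$. By (P3) and (P2), $X$ supports a $(t,t)$-Poincar\'e inequality for some $1<t<p$, with a dilation constant $\tau$. We prove \eqref{eq:RI} with $\lambda=2\tau$.

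Let $B=B(x_0,r)$, let $m$ denote the left-hand side of \eqref{eq:RI}, and cover $\partial E\cap2\tau B$ by balls $B_i=B(x_i,r_i)$ with $r_i\le r$. Let $K$ be the closure of $\tau B$. We keep only finitely many of the balls, still covering the compact set $\partial E\cap K$, and write $S:=\sum_i\mu(B_i)/r_i^t$. It suffices to show that $m\lesssim r^tS$. If $\sum_i\mu(2B_i)\ge m/2$, this is clear. Otherwise, set
\[
u:=\max\Big\{\chi_E,\ \max_i\min\{1,(2-d(x_i,\cdot)/r_i)_+\}\Big\}.
\]
Near a point of $\partial E\cap K$ we have $u=1$, and near any other point of $K$ the function $\chi_E$ is constant. Thus $u|_K$ is Lipschitz and extends to a Lipschitz function on $X$, and on $\tau B$ we have $(\Lip u)^t\le\sum_ir_i^{-t}\chi_{3B_i}$. In $B$, each of the sets $\{u=0\}$ and $\{u=1\}$ has measure at least $m/2$. Hence
\[
2^{-t-1}m\le\int_B|u-u_B|^t\,d\mu\lesssim r^t\int_{\tau B}(\Lip u)^t\,d\mu\lesssim r^tS.\qedhere
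\]
\end{proof}

\section{Connectivity, Loewner spaces, and heat kernel bounds}\label{sec:conn}

We now verify \eqref{eq:RI} under the two connectivity conditions. No Sobolev inequality is needed for this.

\begin{lemma}\label{lem:linear}
If $X$ is linearly connected, then it supports a relative isoperimetric inequality of codimension $Q$.
\end{lemma}

\begin{proof}
Let $\lambda:=2L+1$. We may assume that $B=B(x_0,r)$ meets both $E$ and $X\setminus E$. A curve of diameter at most $2Lr$ joining two such points lies in $\lambda B$ and meets $\partial E$. Thus every admissible cover of $\partial E\cap\lambda B$ contains a ball $B(x_i,r_i)$ with $x_i\in(\lambda+1)B$, and $\mu(B(x_i,r_i))/r_i^Q\gtrsim\mu(B)/r^Q$ by \eqref{eq:Q}.
\end{proof}

\begin{lemma}\label{lem:annular}
If $X$ is annularly connected, then it supports a relative isoperimetric inequality of codimension $Q-\sigma$, where
\[
\sigma:=\min\Big\{\frac1{L^2+1},\ s_0,\ \frac{Q-1}2\Big\}
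\]
and $s_0$ is as in \eqref{eq:reverse}.
\end{lemma}

\begin{proof}
Let $t:=Q-\sigma$, $\lambda:=2L+3$, and $B=B(x_0,r)$. We may assume that $X$ has more than one point and that $r<2\diam X$. Indeed, if $r\ge r_0:=\frac32\diam X$, then $B=X$ and $r^t\HH_r^{-t}(\partial E)\ge\min\{\mu(X),r_0^t\HH_{r_0}^{-t}(\partial E)\}$.

Given a cover of $\partial E\cap\lambda B$ by balls of radii at most $r$, select finitely many of them, $B_i=B(x_i,r_i)$, which meet and cover the compact set
\[
F:=\{x\in\partial E:d(x,x_0)\le(2L+2)r\}.
\]
Let $\delta:=\sum_i(r_i/r)^\sigma$. By \eqref{eq:Q} we have $\delta\mu(B)\lesssim r^t\sum_i\mu(B_i)/r_i^t$, so it suffices to show that
\begin{equation}\label{eq:delta}
\min\{\mu(B\cap E),\,\mu(B\setminus E)\}\lesssim\delta\,\mu(B).
\end{equation}
For this we may assume that $\delta<1/(2L^2)$.

We first merge balls which are too close to each other. If the family contains two balls $B(z,\ell)$ and $B(z',\ell')$ with $\ell\ge\ell'$ and $d(z,z')<\ell+L^2\ell'$, replace them by $B(z,\ell+(L^2+1)\ell')$, which contains both. This does not increase the sum of the $\sigma$-th powers of the radii, because
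\[
\big(\ell+(L^2+1)\ell'\big)^\sigma\le\ell^\sigma\Big(1+\sigma(L^2+1)\frac{\ell'}\ell\Big)\le\ell^\sigma\Big(1+\frac{\ell'}\ell\Big)\le\ell^\sigma+(\ell')^\sigma.
\]
After finitely many steps we obtain a cover of $F$ by balls $D_j=B(z_j,\ell_j)$, with $\ell_1\ge\dots\ge\ell_n$, such that
\begin{equation}\label{eq:merged}
\sum_j\frac{\ell_j}r\le\sum_j\Big(\frac{\ell_j}r\Big)^\sigma\le\delta,\qquad D_i\cap L^2D_j=\varnothing\quad\text{for }i<j.
\end{equation}

\medskip
\noindent{\it Claim:} The set $B\setminus\bigcup_jLD_j$ does not meet both $E$ and $X\setminus E$.

\medskip
\noindent{\it Proof of claim:} Suppose it contains $x\in E$ and $y\notin E$, and join these points by a curve $\gamma_0$ in $(2L+1)B$. We inductively construct curves $\gamma_j$ from $x$ to $y$ which avoid $D_1,\dots,D_j$. If $\gamma_{j-1}$ avoids $D_j$, let $\gamma_j:=\gamma_{j-1}$. Otherwise, consider the first and last points of $\gamma_{j-1}$ at distance at most $L\ell_j$ from $z_j$. Since $x,y\notin LD_j$, both are at distance exactly $L\ell_j$. By annular connectivity, we can replace the part of $\gamma_{j-1}$ between them with a curve in $L^2D_j\setminus D_j$. By \eqref{eq:merged}, the resulting curve $\gamma_j$ avoids $D_1,\dots,D_j$, and it lies within distance $2L^2\ell_j$ of $\gamma_{j-1}$. As $2L^2\sum_j\ell_j<r$, the curve $\gamma_n$ lies in $(2L+2)B$ and avoids $F$. It thus joins $E$ to $X\setminus E$ without meeting $\partial E$, which is impossible.

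\medskip
If $LD_j$ contains a point $y\in B$, then $LD_j\subset B(y,2L\ell_j)$ and $2L\ell_j\le r$. By the claim, \eqref{eq:reverse}, and $\sigma\le s_0$, the left-hand side of \eqref{eq:delta} is therefore at most
\[
\sum_j\mu(B\cap LD_j)\lesssim\sum_j\Big(\frac{\ell_j}r\Big)^{s_0}\mu(B)\le\delta\,\mu(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
By Lemma~\ref{lem:Sob}$(ii)$, $X$ supports a $q$-Sobolev inequality, and $q>1$ in both cases. Apply Theorem~\ref{thm:main} with exponent $q$, using Lemma~\ref{lem:linear} for $(i)$ and Lemma~\ref{lem:annular} for $(ii)$. The last assertion follows from $(i)$, (P4), and Lemma~\ref{lem:Sob}$(iii)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Loewner}]
A complete Ahlfors $Q$-regular space is $Q$-Loewner if and only if it supports a $(1,Q)$-Poincar\'e inequality \cite{HK98,HKST}. Such a space is annularly connected by \cite{Ko07}, see also \cite[Section~9.4]{HKST}, and it supports a $Q$-Sobolev inequality by Lemma~\ref{lem:Sob}$(iii)$. The converse is Theorem~\ref{thm:conn}$(ii)$ with $p=q=Q$.
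\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:heat}]
Under doubling, the assumed upper bound implies the $2$-Sobolev inequality \eqref{eq:Sob}, see \cite{BCS15}. Since $M$ is geodesic, the first assertion follows from Theorem~\ref{thm:conn}$(i)$. Under doubling, both the two-sided Gaussian bound and the parabolic Harnack inequality are equivalent to the $(2,2)$-Poincar\'e inequality \cite{Gr91,SC92,SC02}, and hence by (P2) to the $(1,2)$-Poincar\'e inequality. The second assertion is then Theorem~\ref{thm:main} with $p=2$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $X$ consist of two copies of $\R^n$, $n\ge2$, glued at the origin, with the length metric and with Lebesgue measure on each copy. If $E_1,E_2$ are the parts of a bounded set $E$ in the two copies and $\omega_n$ is the volume of the unit ball, then
\[
P(E,X)\ge P(E_1)+P(E_2)\ge n\omega_n^{1/n}\big(|E_1|^{\frac{n-1}n}+|E_2|^{\frac{n-1}n}\big)\ge n\omega_n^{1/n}\mu(E)^{\frac{n-1}n}.
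\]
Thus \eqref{eq:iso} and \eqref{eq:A} hold with $Q=n$ and $A=2$, and $X$ supports all $p$-Sobolev inequalities by Theorem~\ref{thm:iso}$(i)$. It also satisfies \eqref{eq:RI} with $t=n$, by Lemma~\ref{lem:linear}. However, $X$ supports no $(1,n)$-Poincar\'e inequality, since the origin has zero $n$-capacity. Hence the strict inequalities $t<p$ in Theorem~\ref{thm:main}, $q>Q$ in Theorem~\ref{thm:conn}$(i)$, and $A<2$ in Theorem~\ref{thm:iso} are all needed.

On the other hand, $\R$ with the metric $|x-y|^{1/2}$ and Lebesgue measure satisfies \eqref{eq:RI} with $t=2$, again by Lemma~\ref{lem:linear}. It has no nonconstant rectifiable curves, and so it supports no Poincar\'e inequality. Thus the Sobolev inequality cannot be removed from Theorem~\ref{thm:main}.
\end{remark}

\section{Structure of spaces supporting a Sobolev inequality}\label{sec:structure}

In this section we prove Theorem~\ref{thm:structure}. We equip $X$ with the distance generated by the functions whose gradient is at most one, in the manner of the intrinsic distance of a Dirichlet form \cite{St94}. The main point is that, by Lemma~\ref{lem:thick}, the new balls have measure comparable to the old ones.

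\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Suppose that $X$ supports a $p$-Sobolev inequality. Let $\LL$ be the set of bounded $u\in N^{1,p}_\loc(X)$ with $g_u\le1$ almost everywhere. By (N1) and (N2), $\LL$ is closed under maxima, minima, and uniformly bounded almost everywhere limits. It is also closed under changing signs and adding constants.

\medskip
\noindent{\it Step 1: Construction of $Y$.}
Choose a sequence $\{u_k\}$ of Borel functions which is dense in $\LL$ for the topology of $L^1_\loc(X)$, and which includes the functions $\min\{d(x',\cdot),m\}$ for all $m\in\N$ and all $x'$ in a countable dense set. Let $X_0$ be a Borel set of full measure consisting of common Lebesgue points of the $u_k$. For $x,y\in X_0$, set
\[
\rho_n(x,y):=\max_{k\le n}|u_k(x)-u_k(y)|,\qquad\rho(x,y):=\sup_n\rho_n(x,y).
\]
Then $\rho$ is a metric on $X_0$ with values in $[0,\infty]$, and $\rho\ge d$.

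Fix $x\in X_0$. The function $\rho_n(x,\cdot)$ belongs to $\LL$, vanishes at $x$, and has $x$ as a Lebesgue point. Its potential at $(x,r)$ is at most $2r$, so Lemma~\ref{lem:thick} gives
\[
\mu(\{y\in X_0\cap B(x,r):\rho_n(x,y)\le2C_0r\})\ge a\,\mu(B(x,r)).
\]
These sets decrease with $n$. Letting $n\to\infty$ and using doubling and $\rho\ge d$, we obtain
\begin{equation}\label{eq:rhoballs}
c\,\mu(B(x,r))\le\mu(\{y\in X_0:\rho(x,y)<r\})\le\mu(B(x,r)),\qquad x\in X_0,\ r>0.
\end{equation}
In particular, a $d$-bounded subset of $X_0$ which is $\eps$-separated for $\rho$ is finite, so $(X_0,\rho)$ is separable.

Let $(Y,\rho)$ be the completion of $(X_0,\rho)$ and let $\iota:X_0\to Y$ be the inclusion. It is a Borel map, since $Y$ is separable and each $\rho(x,\cdot)$ is Borel. Let $\nu:=\iota_\#\mu$, and let $\pi:Y\to X$ be the $1$-Lipschitz map with $\pi\circ\iota=\mathrm{id}$. Then $\pi_\#\nu=\mu$, and $\pi$ is injective on the set $\iota(X_0)=\{z\in\pi^{-1}(X_0):\iota(\pi(z))=z\}$, which is Borel and has full measure. By \eqref{eq:rhoballs}, the density of $\iota(X_0)$, and doubling,
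\begin{equation}\label{eq:Yballs}
c\,\mu(B(\pi(z),r))\le\nu(B_Y(z,r))\le\mu(B(\pi(z),r)),\qquad z\in Y,\ r>0,
\end{equation}
with a smaller $c$.

Suppose that $z_1,\dots,z_m\in Y$ are at infinite distance from each other, and fix $x_0\in X$. For large $r$, the balls $B_Y(z_i,2r)$ are disjoint, lie in $\pi^{-1}(B(x_0,4r))$, and have measure at least $c\mu(B(x_0,r))$. Hence $m\le C_\mu^2/c$. So $Y$ splits into finitely many classes $Y_1,\dots,Y_N$ of points at finite mutual distance. Each $Y_i$ is a complete metric space, and by \eqref{eq:Yballs} it is doubling and satisfies \eqref{eq:Q} with the same exponent $Q$. Also, $\pi$ is regular.

\medskip
\noindent{\it Step 2: Lipschitz functions on $Y$.} We show the following.
\begin{enumerate}
\item[(a)] If $f:Y\to\R$ is bounded and Lipschitz, then $f\circ\iota\in N^{1,p}_\loc(X)$ and $g_{f\circ\iota}\le(\Lip^af)\circ\iota$ almost everywhere.
\item[(b)] If $f:Y\to\R$ is continuous and $f\circ\iota\in\LL$, then $f$ is $1$-Lipschitz.
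\end{enumerate}

For $x\in X_0$ and $R\ge0$, we have $\min\{\rho(x,\cdot),R\}=\lim_n\min\{\rho_n(x,\cdot),R\}\in\LL$. If $f$ is bounded and $1$-Lipschitz and $\{z_k\}\subset\iota(X_0)$ is dense in $Y$, then
\[
f=\inf_k\min\{f(z_k)+\rho(z_k,\cdot),\ \sup f\},
\]
and so $f\circ\iota\in\LL$. By scaling, $g_{f\circ\iota}\le\Lambda$ whenever $f$ is bounded and $\Lambda$-Lipschitz, $\Lambda>0$. Now let $U$ belong to a countable base of $Y$, and let $\Lambda$ be a rational number greater than the Lipschitz constant of $f|_U$. Then $f|_U$ has a bounded $\Lambda$-Lipschitz extension to $Y$, and (N1) gives $g_{f\circ\iota}\le\Lambda$ almost everywhere on $\iota^{-1}(U)$. Taking the infimum over these countably many pairs $(U,\Lambda)$ proves (a).

In (b), $f\circ\iota$ is the almost everywhere limit of a sequence of the functions $u_k$, each of which is $1$-Lipschitz for $\rho$. Thus $f$ is $1$-Lipschitz on the image of a set of full measure. This image is dense by \eqref{eq:Yballs}, and (b) follows.

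\medskip
\noindent{\it Step 3: Each $Y_i$ is geodesic.}
Let $z,w\in Y_i$ and $s>\rho(z,w)/2$, and suppose that $B_Y(z,s)\cap B_Y(w,s)=\varnothing$. Put
\[
f_1:=(s-\rho(z,\cdot))_+,\qquad f_2:=(s-\rho(w,\cdot))_+,\qquad f:=f_1-f_2.
\]
At each point, $f$ equals $f_1$ or $-f_2$. By (a) and (N1), we get $f\circ\iota\in\LL$, so $f$ is $1$-Lipschitz by (b). But $f(z)-f(w)=2s>\rho(z,w)$, a contradiction. Hence any two points of $Y_i$ have approximate midpoints. Since closed balls in $Y_i$ are compact, they have midpoints, and so the complete space $Y_i$ is geodesic.

\medskip
\noindent{\it Step 4: Sobolev functions and the Poincar\'e inequality.}
Composition with $\pi$ and with $\iota$ gives mutually inverse isometries between $L^p(\mu)$ and $L^p(\nu)$. If $f\in N^{1,p}(Y)$, then (N3) on each $Y_i$, together with (a) and (N2), shows that $f\circ\iota\in N^{1,p}(X)$ and $g_{f\circ\iota}\le g_f\circ\iota$. For Lipschitz $u$ on $X$ we have $\Lip^a(u\circ\pi)\le(\Lip^au)\circ\pi$. Thus, if $u\in N^{1,p}(X)$, then (N3) on $X$ and (N2) on $Y$ show that $u\circ\pi\in N^{1,p}(Y)$ and $g_{u\circ\pi}\le g_u\circ\pi$. The two inequalities prove $(ii)$.

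If $f\in N^{1,p}(Y)$ vanishes outside $B_Y(z,r)$, then $f\circ\iota$ vanishes outside $B(\pi(z),r)$. By $(ii)$ and \eqref{eq:Yballs}, each $Y_i$ therefore inherits the $p$-Sobolev inequality from $X$. Now Step~3 and Theorem~\ref{thm:conn}$(i)$ give $(i)$.

\medskip
\noindent{\it Step 5: The converse.}
Let $\pi:Y\to X$ be any regular map, where the finitely many pieces of $Y$ are complete and doubling and support a $(1,p)$-Poincar\'e inequality. Let $u$ be Lipschitz and vanish outside $B=B(x,r)$, and let $Z$ be a maximal $r$-separated subset of $\pi^{-1}(B)$. The balls $B_Y(z,r/2)$, $z\in Z$, are disjoint subsets of $\pi^{-1}(2B)$, and their measures are comparable to $\mu(B)$ by \eqref{eq:regular}. Hence $\#Z\lesssim1$. By (P2), there is $\kappa>1$ such that for each $z\in Z$,
\[
\left(\frac1{\mu(B)}\int_{B_Y(z,r)}|u\circ\pi|^{\kappa p}\,d\nu\right)^{1/\kappa}\lesssim\frac1{\mu(B)}\int_Y\big(r^p(\Lip^au)^p+|u|^p\big)\circ\pi\,d\nu.
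\]
The balls $B_Y(z,r)$ cover $\pi^{-1}(B)$ and $\pi_\#\nu=\mu$, so summing over $Z$ gives \eqref{eq:SobLip}. Lemma~\ref{lem:Sob}$(i)$ completes the proof.
\end{proof}

\section{Global isoperimetric inequalities and volume growth}\label{sec:iso}

It remains to prove Theorem~\ref{thm:iso}. Part $(i)$ is a short application of the coarea formulas.

\begin{proof}[Proof of Theorem~\ref{thm:iso}$(i)$]
Let $u$ be Lipschitz with bounded support. By Minkowski's inequality, $\|u\|_{L^q}\le\int_0^\infty\mu(\{|u|>s\})^{1/q}\,ds$ for $q\ge1$. Under \eqref{eq:iso}, the coarea formula then gives
\begin{equation}\label{eq:global}
\|u\|_{L^{Q/(Q-1)}}\lesssim\int_X\Lip u\,d\mu.
\end{equation}
Under \eqref{eq:fraciso}, Tonelli's theorem gives, as in \cite[Lemma~2.3]{KLLZ},
\begin{align*}
\|u\|_{L^{Q/(Q-\theta)}}&\lesssim(1-\theta)\int_X\int_X\frac{|u(x)-u(y)|}{d(x,y)^{Q+\theta}}\,d\mu(y)\,d\mu(x)\\
&\lesssim R^{1-\theta}\int_X\Lip_Ru\,d\mu+\frac{1-\theta}{\theta R^\theta}\|u\|_{L^1}
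\end{align*}
for every $R>0$. In the last step we split the integral at $d(x,y)=R$ and summed over dyadic annuli. Letting $\theta\to1^-$ with Fatou's lemma, and then $R\to0$ with dominated convergence, we again obtain \eqref{eq:global}.

Since $\mu(B(x,r))^{1/Q}\lesssim r$, \eqref{eq:global} implies \eqref{eq:SobLip} with $p=1$ and $\kappa=Q/(Q-1)$. The assertions now follow from Lemma~\ref{lem:Sob}, Theorem~\ref{thm:conn}, and Corollary~\ref{cor:Loewner}.
\end{proof}

For part $(ii)$, we multiply $\mu$ by a constant so that $QC_I=1$. This does not change $A$. The idea is familiar from minimal surfaces of density less than two: if a set splits a ball along a small interface, then the set and its complement must each grow at almost the full rate, and there is no room for both. We first recall the usual differential inequality.

\begin{lemma}\label{lem:ode}
Assume \eqref{eq:iso} with $QC_I=1$. Let $E$ be measurable, let $x\in X$ and $R>0$, and put $m(s):=\mu(E\cap B(x,s))$. Then for almost every $s\in(0,R)$,
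\[
Q\,m(s)^{(Q-1)/Q}\le m'(s)+P(E,B(x,R)).
\]
\end{lemma}

\begin{proof}
Let $m$ be differentiable at $s$, and let $0<h<R-s$. Set
\[
\varphi_h:=\min\{1,(s+h-d(x,\cdot))_+/h\},\qquad S_h:=\{s\le d(x,\cdot)\le s+h\}.
\]
Choose locally Lipschitz functions $0\le u_k\le1$ converging to $\chi_E$ in $L^1_\loc(B(x,R))$, with upper gradients $g_k$ whose integrals tend to $P(E,B(x,R))$. The function $\varphi_hu_k$, extended by zero, has the upper gradient $g_k\chi_{B(x,R)}+h^{-1}u_k\chi_{S_h}$. Hence
\[
\|D(\varphi_h\chi_E)\|(X)\le P(E,B(x,R))+h^{-1}\mu(E\cap S_h).
\]
As $h\to0$, the last term tends to $m'(s)$ and $\varphi_h\chi_E\to\chi_{E\cap B(x,s)}$ in $L^1(X)$. Lower semicontinuity and \eqref{eq:iso} for $E\cap B(x,s)$ give the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}$(ii)$]
For $E=X$, Lemma~\ref{lem:ode} says that the increasing function $\mu(B(x,s))^{1/Q}$ has derivative at least $1$ almost everywhere. Thus $\mu(B(x,r))\ge r^Q$.

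Assume now that $\mu(B(x,r))\le Ar^Q$ with $A<2$. Let $\gamma:=2^{-Q-1}$, and choose $\Lambda>1$ and $0<\eps<1$ such that
\begin{equation}\label{eq:Lambda}
2\big((1-\eps)(\Lambda-1)\big)^Q>A\Lambda^Q.
\end{equation}

\medskip
\noindent{\it Claim:} If $\mu(B(x,\ell)\cap E)\ge\gamma\ell^Q$ and $\mu(B(x,\ell)\setminus E)\ge\gamma\ell^Q$, then
\[
P(E,B(x,\Lambda\ell))\ge\eps Q\gamma^{(Q-1)/Q}\ell^{Q-1}.
\]

\noindent{\it Proof of claim:} Suppose not. Since $m(s)=\mu(E\cap B(x,s))\ge\gamma\ell^Q$ for $s\ge\ell$, Lemma~\ref{lem:ode} gives $(m^{1/Q})'\ge1-\eps$ almost everywhere in $(\ell,\Lambda\ell)$. Therefore
\[
\mu(E\cap B(x,\Lambda\ell))\ge\big((1-\eps)(\Lambda-1)\ell\big)^Q.
\]
The same bound holds for $X\setminus E$, which has the same perimeter. Adding the two bounds and using \eqref{eq:Lambda}, we get $\mu(B(x,\Lambda\ell))>A(\Lambda\ell)^Q$, a contradiction.

\medskip
We finish with the covering argument used for boxing inequalities, compare \cite[Section~6]{KLLZ}. Let $B=B(x_0,r)$ and let $E$ be measurable. Passing to the complement if necessary, we may assume that $\mu(B\cap E)\le\mu(B)/2$. Let $x\in B\cap E$ be a density point of $E$. The inequality
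\[
\mu(B(x,\ell)\setminus E)\ge\gamma\ell^Q
\]
holds for $\ell=2r$, since $\mu(B\setminus E)\ge r^Q/2$, and it fails for all small $\ell$. Let $\ell_x$ be the smallest of the radii $2^{1-j}r$, $j\ge0$, for which it holds. As it fails for $\ell_x/2$,
\[
\mu(B(x,\ell_x)\cap E)\ge(1-\gamma)(\ell_x/2)^Q\ge\gamma\ell_x^Q,
\]
and so the claim applies to $B(x,\ell_x)$. By the $5$-covering lemma, there are disjoint balls $B(x_i,\Lambda\ell_i)$, with $\ell_i=\ell_{x_i}\le2r$, whose $5$-fold dilates cover almost all of $B\cap E$. Hence
\[
\mu(B\cap E)\le A\sum_i(5\Lambda\ell_i)^Q\lesssim r\sum_iP(E,B(x_i,\Lambda\ell_i))\le r\,P(E,(2\Lambda+1)B).
\]
This is \eqref{eq:reliso}, so $X$ supports a $(1,1)$-Poincar\'e inequality. The failure for $A=2$ was shown in Remark~\ref{rem:sharp}.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AGH20} R. Alvarado, P. G\'orka, P. Haj\l asz, \emph{Sobolev embedding for $M^{1,p}$ spaces is equivalent to a lower bound of the measure}, J. Funct. Anal. 279 (2020), 108628.

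\bibitem{AD14} L. Ambrosio, S. Di Marino, \emph{Equivalent definitions of BV space and of total variation on metric measure spaces}, J. Funct. Anal. 266 (2014), 4150--4188.

\bibitem{AGS13} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Density of Lipschitz functions and equivalence of weak gradients in metric measure spaces}, Rev. Mat. Iberoam. 29 (2013), 969--996.

\bibitem{BCF16} F. Bernicot, T. Coulhon, D. Frey, \emph{Gaussian heat kernel bounds through elliptic Moser iteration}, J. Math. Pures Appl. 106 (2016), 995--1037.

\bibitem{BB11} A. Bj\"orn, J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, EMS Tracts in Mathematics 17, 2011.

\bibitem{BCS15} S. Boutayeb, T. Coulhon, A. Sikora, \emph{A new approach to pointwise heat kernel upper bounds on doubling metric measure spaces}, Adv. Math. 270 (2015), 302--374.

\bibitem{CC} E. Caputo, N. Cavallucci, \emph{Poincar\'e inequality and energy of separating sets}, arXiv:2401.02762.

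\bibitem{Ch99} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999), 428--517.

\bibitem{Co03} T. Coulhon, \emph{Off-diagonal heat kernel lower bounds without Poincar\'e}, J. London Math. Soc. 68 (2003), 795--816.

\bibitem{DS97} G. David, S. Semmes, \emph{Fractured fractals and broken dreams}, Oxford University Press, 1997.

\bibitem{EB19} S. Eriksson-Bique, \emph{Characterizing spaces satisfying Poincar\'e inequalities and applications to differentiability}, Geom. Funct. Anal. 29 (2019), 119--189.

\bibitem{EB23} S. Eriksson-Bique, \emph{Density of Lipschitz functions in energy}, Calc. Var. Partial Differential Equations 62 (2023), arXiv:2012.01892.

\bibitem{Gr91} A. Grigor'yan, \emph{The heat equation on noncompact Riemannian manifolds}, Mat. Sb. 182 (1991), 55--87.

\bibitem{HaKo00} P. Haj\l asz, P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000), no.~688.

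\bibitem{HS01} W. Hebisch, L. Saloff-Coste, \emph{On the relation between elliptic and parabolic Harnack inequalities}, Ann. Inst. Fourier 51 (2001), 1437--1481.

\bibitem{HK98} J. Heinonen, P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998), 1--61.

\bibitem{HKST} J. Heinonen, P. Koskela, N. Shanmugalingam, J. Tyson, \emph{Sobolev spaces on metric measure spaces}, Cambridge University Press, 2015.

\bibitem{Ke03} S. Keith, \emph{Modulus and the Poincar\'e inequality on metric measure spaces}, Math. Z. 245 (2003), 255--292.

\bibitem{KZ08} S. Keith, X. Zhong, \emph{The Poincar\'e inequality is an open ended condition}, Ann. of Math. 167 (2008), 575--599.

\bibitem{KM94} T. Kilpel\"ainen, J. Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. 172 (1994), 137--161.

\bibitem{KLLZ} J. Kline, P. Lahti, J. Li, X. Zhou, \emph{Geometric inequalities related to fractional perimeter: fractional Poincar\'e, isoperimetric, and boxing inequalities in metric measure spaces}, arXiv:2511.04187.

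\bibitem{KMR15} L. Korobenko, D. Maldonado, C. Rios, \emph{From Sobolev inequality to doubling}, Proc. Amer. Math. Soc. 143 (2015), 4017--4028.

\bibitem{Ko07} R. Korte, \emph{Geometric implications of the Poincar\'e inequality}, Results Math. 50 (2007), 93--107.

\bibitem{KoLa14} R. Korte, P. Lahti, \emph{Relative isoperimetric inequalities and sufficient conditions for finite perimeter on metric spaces}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014), 129--154.

\bibitem{Me16} U. Menne, \emph{Weakly differentiable functions on varifolds}, Indiana Univ. Math. J. 65 (2016), 977--1088.

\bibitem{MS} U. Menne, C. Scharrer, \emph{A priori bounds for geodesic diameter. Part III. A Sobolev--Poincar\'e inequality and applications to a variety of geometric variational problems}, arXiv:1709.05504.

\bibitem{Mi03} M. Miranda Jr., \emph{Functions of bounded variation on ``good'' metric spaces}, J. Math. Pures Appl. 82 (2003), 975--1004.

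\bibitem{SC92} L. Saloff-Coste, \emph{A note on Poincar\'e, Sobolev, and Harnack inequalities}, Internat. Math. Res. Notices (1992), no.~2, 27--38.

\bibitem{SC02} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge University Press, 2002.

\bibitem{St94} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces. I}, J. Reine Angew. Math. 456 (1994), 173--196.

\end{thebibliography}

\end{document}
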